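\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\R{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\p{\partial}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{A uniform bound for the Burgers equation with vanishing hyperviscosity and the rate of convergence to the entropy solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equation $\p_tu+\p_xf(u)+\eps(-1)^s\p_x^{2s}u=0$ has no maximum principle when $s\ge2$. Nevertheless, for the Burgers flux $f(u)=u^2/2$, and for any smooth flux with $f''$ bounded between two positive constants, its solutions are shown to satisfy $\|u(t)\|_{L^\infty}\le C\|u_0\|_{L^\infty}$, with $C$ independent of $\eps$, $t$, and $u_0$. For these fluxes this establishes the bound that is a hypothesis in Tadmor's 2004 theorem on vanishing hyperviscosity.

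The proof also gives a rate of convergence to the entropy solution that holds for all bounded data and is optimal up to logarithms. It shows, too, that solutions of period $P$ lie within $CP/t$ of their mean, whatever the initial data and the value of $\eps$.
\end{abstract}

\section{Introduction}

This paper concerns the size of solutions of the hyperviscous conservation law
\begin{equation}\label{HV}
\p_tu+\p_xf(u)+\eps(-1)^s\p_x^{2s}u=0,\qquad u(0)=u_0\in L^\infty(\R),
\end{equation}
where $\eps>0$, $s\ge2$ is an integer, and $f$ is a smooth function with
\begin{equation}\label{convex}
\Lambda^{-1}\le f''\le\Lambda
\end{equation}
for some $\Lambda\ge1$. The main example is the Burgers flux $f(u)=u^2/2$. High-order dissipation is widely used in computations, since it damps the smallest scales while having little effect on the others; it underlies the spectral `super-viscosity' method of Tadmor (1993).

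When $s=1$ the solution never leaves the range of its initial data, and the classical theory of the limit $\eps\to0$ starts from this fact. When $s\ge2$ solutions overshoot, and it is not clear that repeated overshoots cannot accumulate. Tadmor (2004) proved that solutions of \eqref{HV} with a strictly convex flux converge to the entropy solution $\bar u$ of
\begin{equation}\label{CL}
\p_t\bar u+\p_xf(\bar u)=0,\qquad\bar u(0)=u_0,
\end{equation}
\emph{provided that} they are bounded in $L^\infty$ uniformly in $\eps$. Whether they are appears to have remained open, even for the Burgers flux with $s=2$. The main result here, Theorem \ref{main}, is that
\begin{equation}\label{goal}
\|u(t)\|_{L^\infty}\le C_0\|u_0\|_{L^\infty}\qquad\mbox{for all }t\ge0,\ \eps>0,
\end{equation}
where $C_0$ depends only on $s$ and $\Lambda$. Periodic solutions are included, with a constant that does not depend on the period.

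After a rescaling, described in Section \ref{sec:prelim}, one can suppose that $\eps=1$ and $\sup|u|=1$. The problem is then to show that this cannot happen for very small initial data, however large the domain and however long the time interval.

Section \ref{sec:HL} compares the primitive of $u$ with that of $\bar u$, which is given by the Hopf--Lax formula. The two differ by at most $C\log(2+t)$. The key step is an energy estimate whose weight is an exponential of the primitive itself. With this weight the convexity of $f$ produces a negative quartic term, which absorbs the errors caused by the hyperviscosity.

In Section \ref{sec:transfer} the comparison is used at every dyadic scale. The errors are summable, so the maximum principle for \eqref{CL} passes to local averages of $u$, and a local energy estimate turns this into a pointwise bound. The estimate \eqref{goal} follows in Section \ref{sec:main}.

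Section \ref{sec:conseq} contains two consequences. The first is a rate of convergence: with $\nu\sim\eps^{1/(2s-1)}$, the primitives converge uniformly at rate $\nu|\log\nu|$, and for data of bounded variation $u\to\bar u$ in $L^2_{\rm loc}$ at rate $(\nu|\log\nu|)^{1/2}$. Neither power of $\nu$ can be improved. The second is the decay estimate for periodic solutions stated in the abstract.

There are ways to study limits of this kind without a bound in $L^\infty$. Schonbek (1982) developed an $L^p$ version of Tartar's (1979) compensated compactness for diffusive--dispersive equations. Giacomelli \& Otto (2005), Otto (2009), and Goldman, Josien, \& Otto (2015) obtained integral bounds for the Kuramoto--Sivashinsky equation from its resemblance to the inviscid Burgers equation at large scales. Such estimates do not exclude tall, narrow peaks. A uniform pointwise bound for a different fourth-order equation, the Cahn--Hilliard equation with a truncated nonlinearity, is due to Caffarelli \& Muler (1995).

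Several ideas used below have antecedents. The natural entropy for \eqref{HV} is $u^2$, and that one convex entropy is enough to select $\bar u$ was shown by Panov (1994) and by De Lellis, Otto, \& Westdickenberg (2004). The latter test the entropy inequality with a function of the primitive, an argument made quantitative by Lamy \& Otto (2018); this is the origin of the quartic term in Section \ref{sec:HL}. The exponential is that of the Hopf--Cole transformation (Hopf, 1950). Measuring errors through primitives is in the spirit of Nessyahu \& Tadmor (1992). Deducing a Lipschitz bound from approximation at every scale is a method from homogenisation (Avellaneda \& Lin, 1987; Armstrong \& Smart, 2016).

\section{Preliminaries}\label{sec:prelim}

Write $\p=\p_x$, $D=(-1)^s\p^{2s}$, and $\|\cdot\|_\infty$ for the norm in $L^\infty(\R)$. Integrals without limits are over $\R$. Unless stated otherwise, constants $C$ and $c$ are positive and depend only on $s$ and $\Lambda$.

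The kernel $\Gamma_t$ of $\e^{-tD}$ is a Schwartz function with $\|\p^j\Gamma_t\|_{L^1}=C_jt^{-j/2s}$. The contraction mapping theorem applied to
\begin{equation}\label{mild}
u(t)=\Gamma_{\eps t}*u_0-\int_0^t\p\Gamma_{\eps(t-t')}*f(u(t'))\,\d t'
\end{equation}
gives a unique bounded solution for a short time, which can be continued as long as it stays bounded. By parabolic regularity, if it is bounded on $[0,T]\times\R$ then it is smooth for $t>0$, and each derivative is bounded on $[t_1,T]\times\R$ for every $t_1>0$.

Set $h_0(x)=\int_0^xu_0$ and $h(t)=\Gamma_{\eps t}*h_0-\int_0^t\Gamma_{\eps(t-t')}*f(u(t'))\,\d t'$. Then $h(t)\to h_0$ uniformly as $t\to0$, and
\begin{equation}\label{HJ}
h_x=u,\qquad h_t+f(h_x)+\eps Dh=0.
\end{equation}
The entropy solution of \eqref{CL} is $\bar u=\bar h_x$, where
\begin{equation}\label{HL}
\bar h(t,x)=\min_y\Big\{h_0(y)+\max_{p\in\R}\,[p(x-y)-tf(p)]\Big\}
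\end{equation}
is Lipschitz and satisfies $\bar h_t+f(\bar h_x)=0$ almost everywhere. Both $\|\bar u(t)\|_\infty$ and the total variation of $\bar u(t)$ are non-increasing, and Oleinik's inequality $\bar u_x\le\Lambda/t$ holds. For these facts see Evans (2010, Chapter 3) and Dafermos (2016).

Two changes of variable will be used. Both preserve \eqref{convex}, and both act in the same way on $(u,h)$ and on $(\bar u,\bar h)$. First, for any constant $u_*$ the function $u(t,x+f'(u_*)t)-u_*$ solves \eqref{HV} with the flux $v\mapsto f(u_*+v)-f(u_*)-f'(u_*)v$, which vanishes at $v=0$ together with its derivative. Second, for $A>0$ one can write
\begin{equation}\label{scaling}
u(t,x)=A\tilde u\Big(\frac{At}{\mu},\frac x\mu\Big),\quad h(t,x)=A\mu\tilde h\Big(\frac{At}{\mu},\frac x\mu\Big),\quad\mu=\Big(\frac\eps A\Big)^{1/(2s-1)};
\end{equation}
then $\tilde u$ solves \eqref{HV} with $\eps=1$ and the flux $v\mapsto A^{-2}f(Av)$. Any bounded solution can therefore be put in the following form.

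\begin{definition}
A solution of \eqref{HV} is normalised on $[0,T]$ if $\eps=1$, $f(0)=f'(0)=0$, and $\|u(t)\|_\infty\le1$ for all $t\in[0,T]$.
\end{definition}

\begin{lemma}\label{easy}
If $u$ is normalised on $[0,T]$ then $\|u(t)\|_\infty\le C\e^{Ct}\|u_0\|_\infty$ for $t\in[0,T]$, and
$$
\|u_x(t)\|_\infty\le C\sup_{0\le t'\le t}\|u(t')\|_\infty\qquad\mbox{for }1\le t\le T.
$$
\end{lemma}

\begin{proof}
Since $|f(u)|\le\Lambda|u|$, the first bound follows from \eqref{mild} and the singular Gronwall inequality. For the second, differentiate \eqref{mild} started at time $t-1$, and note that $\|\p^2\Gamma_t\|_{L^1}=Ct^{-1/s}$ is integrable on $(0,1)$.
\end{proof}

\section{Comparison with the Hopf--Lax formula}\label{sec:HL}

\subsection{A weighted interpolation inequality}

The following lemma controls the terms that appear when derivatives fall on an exponential weight. It is related to the inequalities of Lions \& Villani (1995).

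\begin{lemma}\label{interp}
Let $m\ge2$, and let $\Pi$ be a fixed linear combination of products $\p^{j_1}w\cdots\p^{j_n}w$ with $n\ge2$, every $j_i\ge1$, and $j_1+\cdots+j_n=m$. For each $\eta>0$ there is a constant $C_\eta$ such that
$$
\int\e^w\Pi^2\le\eta\int\e^w|\p^mw|^2+C_\eta\int\e^w|w_x|^{2m}
$$
whenever $w$ is smooth, $\p w,\ldots,\p^mw$ are bounded, and $\e^w$ decays exponentially.
\end{lemma}

\begin{proof}
Put $N_j=(\int\e^w|\p^jw|^{2m/j})^{1/2m}$, $N_*=\max_{1\le j<m}N_j$, and $N=\max(N_*,N_m)$. H\"older's inequality gives $\int\e^w\Pi^2\le CN_*^{2m}$, so it is enough to show that $N_*\le\eta N_m+C_\eta N_1$ for every $\eta>0$.

For $2\le j<m$ and $q=2m/j>2$, integration by parts yields
$$
\int\e^w|\p^jw|^q=-\int\e^w\,\p^{j-1}w\,|\p^jw|^{q-2}\big[w_x\,\p^jw+(q-1)\p^{j+1}w\big].
$$
Using H\"older's inequality again,
$$
N_j^{2m}\le N_{j-1}^{j-1}\big[N_1N_j^{2m-j}+(q-1)N_j^{2m-2j}N_{j+1}^{j+1}\big]\le CN_{j-1}N^{2m-1}.
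$$
Induction on $j$ now shows that $N_*\le CN_1^\gamma N^{1-\gamma}$ for some $\gamma=\gamma(m)>0$. Since $N\le N_*+N_m$, Young's inequality completes the proof.
\end{proof}

\subsection{Smooth barriers}

Suppose that $f(0)=f'(0)=0$, and for $\tau>0$ define
$$
K(\tau,z)=\max_{|p|\le2}\,[pz-\tau f(p)].
$$
The maximum is attained at the point of $[-2,2]$ nearest to $(f')^{-1}(z/\tau)$, and this point is $K_z(\tau,z)$. Hence $K$ is $C^1$ and
\begin{equation}\label{K}
K_\tau+f(K_z)=0,\qquad|K_z|\le2,\qquad0\le K_{zz}\le\Lambda/\tau.
\end{equation}
Also $|K_\tau|\le2\Lambda$, $K(\tau,0)=0$, and, taking $p=\pm\delta$,
\begin{equation}\label{Klow}
K(\tau,z)\ge\delta|z|-\Lambda\delta^2\tau/2\qquad\mbox{for }0\le\delta\le2.
\end{equation}

If $\|u_0\|_\infty\le1$ then \eqref{HL} can be written as
\begin{equation}\label{HLK}
\bar h(t,x)=\min_y\,\{h_0(y)+K(t,x-y)\}.
\end{equation}
Indeed, the right-hand side is no larger than that of \eqref{HL}. It is attained, by \eqref{Klow}, and at a minimiser $|K_z(t,x-y)|\le1$, so the restriction $|p|\le2$ has no effect there. At such a point $x-y=tf'(K_z)$, and so $|x-y|\le\Lambda t$.

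Fix a smooth $\rho\ge0$ with support in $[-1,1]$ and integral one, and set $Z(\tau,\cdot)=K(\tau,\cdot)*\rho$.

\begin{lemma}\label{barrier}
The function $Z$ satisfies $|Z-K|\le2$, $|Z_z|\le2$, and $|\p_z^jZ|\le C/\tau$ for $2\le j\le2s$. The residual $R=Z_\tau+f(Z_z)$ satisfies $|R|+|R_z|\le C/\tau^2$.
\end{lemma}

\begin{proof}
The bounds on $Z$ are immediate from \eqref{K}, which also shows that $R=f(K_z*\rho)-f(K_z)*\rho$ and that $|K_z(z-y)-Z_z(z)|\le2\Lambda/\tau$ for $|y|\le1$. Expanding $f$ about $Z_z(z)$, the linear term integrates to zero, and so $|R|\le C/\tau^2$. Finally
$$
R_z(z)=\int\rho(y)\big[f'(Z_z(z))-f'(K_z(z-y))\big]K_{zz}(z-y)\,\d y,
$$
and each of the last two factors is bounded by $C/\tau$.
\end{proof}

\subsection{A logarithmic error estimate}

\begin{proposition}\label{log}
If $u$ is normalised on $[0,T]$ then
$$
\|h(T)-\bar h(T)\|_\infty\le C\log(2+T).
$$
\end{proposition}

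\begin{proof}
Fix $y\in\R$. To bound $h$ from above take
\begin{equation}\label{upper}
\sigma=1,\qquad\tau=1+t,\qquad\zeta(t,x)=h_0(y)+Z(\tau,x-y),
\end{equation}
and to bound it from below take
\begin{equation}\label{lower}
\sigma=-1,\qquad\tau=1+T-t,\qquad\zeta(t,x)=\bar h(T,y)-Z(\tau,y-x).
\end{equation}
In either case $\zeta_t+f(\zeta_x)=R$, with $R$ evaluated at the same point as $Z$. For a constant $\lambda\ge1$ to be chosen, put
$$
H=h-\zeta,\qquad k=\zeta_x,\qquad v=H_x=u-k,\qquad w=\sigma H/\lambda.
$$
Then $|v|\le3$. Since $|h_x|\le1$, it follows from \eqref{Klow} with $\delta=2$ that $\e^w$ decays exponentially in $x$, which justifies the calculations below for $t>0$. Until $\lambda$ is fixed, all constants are independent of it.

Write
$$
g=f(u)-f(k)=f'(k)v+B,\qquad\mbox{so that}\qquad\frac{v^2}{2\Lambda}\le B\le\frac{\Lambda v^2}{2}.
$$
By \eqref{HJ},
\begin{equation}\label{Ht}
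H_t=-g-R-Dh.
\end{equation}

Consider first $E_0=\int\e^w$. Since $w_t=-f'(k)w_x-\sigma\lambda^{-1}(B+R+D\zeta)-Dw$,
$$
\frac{\d E_0}{\d t}=\int\e^w\Big[f''(k)k_x-\frac\sigma\lambda(B+R+D\zeta)\Big]-\int\p^s(\e^w)\,\p^sw.
$$
Here $\p^s(\e^w)=\e^w(\p^sw+\Pi)$, with $\Pi$ as in Lemma \ref{interp} for $m=s$. The final term, including its sign, is therefore at most $C\int\e^w|w_x|^{2s}\le C\lambda^{-2s}\int\e^wv^2$. Using Lemma \ref{barrier},
\begin{equation}\label{E0}
\frac{\d E_0}{\d t}\le\int\e^w\Big[-\frac{\sigma B}{\lambda}+\frac{C_1v^2}{\lambda^{2s}}\Big]+\frac C\tau E_0.
\end{equation}

When $\sigma=-1$ the term involving $B$ has the wrong sign, and a second quantity is needed. In this case let $E_1=\frac12\int\e^wv^2$. Then $\d E_1/\d t=\mathcal L(H_t)$, where
\begin{equation}\label{L}
\mathcal L(\phi)=\int\e^w\Big[v\phi_x-\frac{v^2\phi}{2\lambda}\Big]=\lambda\int\e^w\Big[w_{xx}+\frac{w_x^2}2\Big]\phi;
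\end{equation}
the second form follows by integrating by parts, since $v=-\lambda w_x$. The three terms in \eqref{Ht} will be treated in turn.

For the first, let $Q=\int_k^u(z-k)f'(z)\,\d z$. Direct differentiation gives $vg_x=Q_x+k_xB$, and so
$$
\mathcal L(-g)=-\int\e^w\Big[\frac1\lambda\Big(vQ-\frac{v^2g}2\Big)+k_xB\Big].
$$
The convexity of $f$ enters through the inequality
$$
vQ-\frac{v^2g}2=v\int_k^u\Big(z-\frac{u+k}2\Big)f'(z)\,\d z=\frac v2\int_k^u(z-k)(u-z)f''(z)\,\d z\ge\frac{v^4}{12\Lambda},
$$
which shows that
$$
\mathcal L(-g)\le-\frac1{12\Lambda\lambda}\int\e^wv^4+\frac C\tau E_1.
$$

For the second, Lemma \ref{barrier} and the first form in \eqref{L} give $\mathcal L(-R)\le C\tau^{-2}E_0$.

For the third, use the second form in \eqref{L} and integrate by parts $s-1$ times. Since $h=\zeta-\lambda w$,
\begin{align*}
\mathcal L(-Dh)&=\lambda\int\p^{s-1}\Big[\e^w\Big(w_{xx}+\frac{w_x^2}2\Big)\Big]\p^{s+1}h\\
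&=\int\e^w(\p^{s+1}w+\Pi)(-\lambda^2\p^{s+1}w+\lambda\p^{s+1}\zeta)\\
&\le\int\e^w\Big[-\frac{\lambda^2}2|\p^{s+1}w|^2+2\lambda^2\Pi^2+2|\p^{s+1}\zeta|^2\Big],
\end{align*}
where $\Pi$ is now as in Lemma \ref{interp} for $m=s+1$. That lemma, with $\eta=1/4$, bounds the first two terms together by
$$
C\lambda^2\int\e^w|w_x|^{2s+2}\le\frac{C_2}{\lambda^{2s}}\int\e^wv^4,
$$
and the last contributes at most $C\tau^{-2}E_0$. Altogether
\begin{equation}\label{E1}
\frac{\d E_1}{\d t}\le\Big(\frac{C_2}{\lambda^{2s}}-\frac1{12\Lambda\lambda}\Big)\int\e^wv^4+\frac C\tau E_1+\frac C{\tau^2}E_0.
\end{equation}

Now fix $\lambda=\lambda(s,\Lambda)\ge1$ with $\lambda^{2s-1}\ge12\Lambda\max(C_1,C_2)$.

In case \eqref{upper}, the estimate \eqref{E0} becomes $\d E_0/\d t\le CE_0/(1+t)$. By \eqref{Klow}, $H(0,x)\le C-|x-y|$, so $E_0(0)\le C$ and $E_0(T)\le C(1+T)^C$. Since $|w_x|\le3$, it follows that $\e^{w(T,x)}\le CE_0(T)$, and hence $H(T,x)\le C\log(2+T)$, for every $x$. Recalling that $|K_\tau|\le2\Lambda$,
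$$
h(T,x)\le h_0(y)+K(T,x-y)+C\log(2+T).
$$
Minimising over $y$ gives the upper bound.

In case \eqref{lower}, the estimates \eqref{E0} and \eqref{E1} show that $F=E_1+E_0/\tau$ satisfies $\d F/\d t\le CF/\tau$. At the initial time
$$
H(0,x)\ge h_0(x)+K(T,y-x)-\bar h(T,y)-C.
$$
The right-hand side is at least $-C$ by \eqref{HLK}. It is also at least $|x-y|-C(1+T)$, by \eqref{Klow} and the fact that $\bar h(T,y)\le h_0(y)$. Thus $E_0(0)\le C(1+T)$. Since $F\le CE_0$ and $E_0$ is continuous at $t=0$, Gronwall's inequality yields
$$
E_0(T)\le F(T)\le C(1+T)^C.
$$
As before, this implies that $-H(T,y)\le C\log(2+T)$. Since $\zeta(T,y)\ge\bar h(T,y)-2$ and $y$ was arbitrary, this is the lower bound.
\end{proof}

\section{Transfer of bounds from the inviscid solution}\label{sec:transfer}

Throughout this section $u$ is normalised on $[0,T]$, and $\delta(t)=\|\bar u(t)\|_\infty\le1$.

\subsection{Bounds on local averages}

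Proposition \ref{log} by itself controls averages of $u(t)$ only over intervals much longer than $\log t$. However, it can be applied with any initial time, and doing so repeatedly removes the dependence on $t$.

\begin{lemma}\label{modulus}
For $0<t\le T$ and $x,y\in\R$,
\begin{equation}\label{space}
|h(t,x)-h(t,y)|\le\delta(t/2)|x-y|+C\log(2+|x-y|),
\end{equation}
and for $0<t<t+\tau\le T$,
\begin{equation}\label{time}
|h(t+\tau,x)-h(t,x)|\le\Lambda\delta(t/2)^2\tau+C\log(2+\tau).
\end{equation}
\end{lemma}

\begin{proof}
For $\ell\ge2$ let $m(\ell,t)=\ell^{-1}\sup_x|h(t,x+\ell)-h(t,x)|$. Proposition \ref{log} gives
\begin{equation}\label{top}
m(\ell,t)\le\delta(t)+C\ell^{-1}\log(2+t).
\end{equation}

Suppose that $t>\ell^2$, and put $t'=t-\ell^2$. Starting from time $t'$, the same proposition shows that $h(t,\cdot)$ is within $C\log\ell$ of the Lipschitz function
$$
\psi(x)=\min_y\,\{h(t',y)+K(\ell^2,x-y)\}.
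$$
If $\psi$ is differentiable at $x$ and $y$ is a minimiser then $\psi'(x)=K_z(\ell^2,x-y)$. Comparing $y$ with $y\pm2\ell$ and using \eqref{K},
$$
h(t',y\pm2\ell)-h(t',y)\ge K(\ell^2,x-y)-K(\ell^2,x-y\mp2\ell)\ge\pm2\ell\psi'(x)-2\Lambda.
$$
So $|\psi'|\le m(2\ell,t')+\Lambda/\ell$, and therefore
\begin{equation}\label{step}
m(\ell,t)\le m(2\ell,t-\ell^2)+C\ell^{-1}\log\ell.
\end{equation}
It is essential that the coefficient of $m$ on the right-hand side is one.

Now take any $\ell\ge2$ and $t\in(0,T]$. Let $\ell_j=2^j\ell$, and let $J\ge0$ be the least integer with $\ell_J^2>t/4$. Since $\sum_{j<J}\ell_j^2\le t/3$, one can apply \eqref{step} $J$ times and finish at a time no earlier than $t/2$. Using \eqref{top} there, along with $\log(2+t)\le C\log\ell_J$, gives
$$
m(\ell,t)\le\delta(t/2)+C\sum_{j=0}^J\frac{\log\ell_j}{\ell_j}\le\delta(t/2)+C\frac{\log\ell}\ell.
$$
This is \eqref{space} for $|x-y|\ge2$; for closer points use $|u|\le1$.

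For \eqref{time}, note that $h(t+\tau,x)$ is within $C\log(2+\tau)$ of $\min_y\{h(t,y)+K(\tau,x-y)\}$. This minimum is at most $h(t,x)$. It is attained with $|x-y|\le\Lambda\tau$, so by \eqref{space} and \eqref{Klow} it is at least $h(t,x)-\Lambda\delta(t/2)^2\tau-C\log(2+\tau)$.
\end{proof}

\subsection{From averages to pointwise bounds}

Lemma \ref{modulus} still allows peaks of height one and width of order one. These are excluded by showing that too little energy can reach them. The estimate uses the weight
$$
\chi(x)=\exp\big(-\sqrt{1+x^2/\ell^2}\,\big),\qquad\mbox{for which}\qquad|\p^j\chi|\le C_j\ell^{-j}\chi,
$$
and the inequality
\begin{equation}\label{Garding}
\int\chi uDu\ge\frac12\int\chi|\p^su|^2-\frac C{\ell^{2s}}\int\chi u^2.
\end{equation}
To check \eqref{Garding}, rescale so that $\ell=1$ and put $a_j=(\int\chi|\p^ju|^2)^{1/2}$. The left-hand side equals $\int\p^s(\chi u)\p^su\ge a_s^2-Ca_s\sum_{j<s}a_j$. Integration by parts gives $a_j^2\le a_{j-1}(a_{j+1}+Ca_j)$ for $1\le j<s$, and so $\max_{j<s}a_j\le\eta a_s+C_\eta a_0$, as in the proof of Lemma \ref{interp}.

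\begin{proposition}\label{small}
For each $\eta>0$ there exist $\delta_0>0$ and $T_0\ge1$, depending only on $\eta$, $s$, and $\Lambda$, with the following property. If $u$ is normalised on $[0,T]$, $T\ge T_0$, and $\|\bar u(T/4)\|_\infty\le\delta_0$, then $\|u(T)\|_\infty\le\eta$.
\end{proposition}

\begin{proof}
Take $\delta_0=1/\ell$ and $T_0=2\ell^2$, where $\ell$ will be chosen large. By translation it is enough to estimate $u(T,0)$.

For $t\in[T-\ell^2,T]$ one has $\delta(t/2)\le\delta(T/4)\le1/\ell$, so Lemma \ref{modulus} gives
$$
|h(t,x)-h(T,0)|\le C(\log\ell+|x|/\ell).
$$
Multiply \eqref{HJ} by $\chi$, integrate over $[T-\ell^2,T]\times\R$, and move $D$ onto $\chi$. Since $f(u)\ge u^2/2\Lambda$, this yields
\begin{equation}\label{L2}
\int_{T-\ell^2}^T\int\chi u^2\le C(1+\ell^{2-2s})\ell\log\ell\le C\ell\log\ell.
\end{equation}
In particular there is a time $t_1\in[T-\ell^2,T]$ at which $\int\chi u^2\le C\ell^{-1}\log\ell$.

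Next multiply \eqref{HV} by $\chi u$. The flux contributes $\int\chi_xq(u)$, where $q(u)=\int_0^uzf'(z)\,\d z$ satisfies $|q(u)|\le\Lambda|u|^3$. Integrating from $t_1$ to $T$ and using \eqref{Garding} and \eqref{L2},
\begin{equation}\label{energy}
\int\chi u(T)^2+\int_{t_1}^T\!\!\int\chi|\p^su|^2\le\frac{C\log\ell}\ell+\frac C\ell\int_{t_1}^T\!\!\int\chi|u|^3.
\end{equation}

To estimate the cubic term, divide $\R$ into intervals $I$ of length $b$, where $1\le b\le\ell$. On the unit interval $\|\phi'\|_{L^\infty}\le C(\|\phi\|_{L^\infty}+\|\p^{s+1}\phi\|_{L^2})$. Rescaling this, and noting from \eqref{space} that the oscillation of $h(t,\cdot)$ on $I$ is at most $C\log\ell$, shows that
$$
|u|\le\alpha+\beta_I\quad\mbox{on }I,\qquad\mbox{where}\quad\alpha=\frac{C\log\ell}b,\quad\beta_I=Cb^{s-1/2}\|\p^su\|_{L^2(I)}.
$$
At each point of $I$ either $|u|\le2\alpha$ or $|u|\le2\beta_I$; since also $|u|\le1$, in both cases $|u|^3\le2\alpha u^2+4\beta_I^2$. The weight $\chi$ varies by a factor of at most $\e$ on each $I$, so summing over the intervals gives
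$$
\int\chi|u|^3\le\frac{C\log\ell}b\int\chi u^2+Cb^{2s}\int\chi|\p^su|^2.
$$

Choose $b=c\ell^{1/2s}$, with $c$ small enough that the last term can be absorbed by the left-hand side of \eqref{energy}; then $1\le b\le\ell$ once $\ell$ is large. Using \eqref{L2} once more,
$$
\int\chi u(T)^2\le C\ell^{-1/2s}(\log\ell)^2.
$$
Finally, $\|u_x(T)\|_\infty\le C$ by Lemma \ref{easy}, so $|u(T,0)|^3\le C\int\chi u(T)^2$. This is at most $\eta^3$ for $\ell$ sufficiently large.
\end{proof}

\section{The uniform bound}\label{sec:main}

\begin{theorem}\label{main}
Let $s\ge2$ be an integer and let $f$ be a smooth function satisfying \eqref{convex}. There is a constant $C_0=C_0(s,\Lambda)\ge1$ such that, for every $\eps>0$ and every $u_0\in L^\infty(\R)$, the solution of \eqref{HV} exists for all $t\ge0$ and satisfies
\begin{equation}\label{bound}
\|u(t)-u_*\|_\infty\le C_0\|u_0-u_*\|_\infty\qquad\mbox{for all }t\ge0,\ u_*\in\R.
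\end{equation}
\end{theorem}

\begin{proof}
Take $\delta_0$ and $T_0$ from Proposition \ref{small} with $\eta=1/2$. By Lemma \ref{easy} there is a $\delta_1\in(0,\min(1,\delta_0)]$ such that any normalised solution with $\|u_0\|_\infty\le\delta_1$ satisfies $\|u(t)\|_\infty\le1/2$ for $t\le T_0$. Since $\|\bar u(t/4)\|_\infty\le\|u_0\|_\infty$, Proposition \ref{small} gives the same bound for $t\ge T_0$. So such a solution is bounded by $1/2$ on the whole interval on which it is normalised.

Now let $u$ be any solution. By the first change of variable in Section \ref{sec:prelim} one can assume that $u_*=0$ and $f(0)=f'(0)=0$; the case $u_0=0$ is trivial. Take $T$ less than the maximal existence time, and rescale as in \eqref{scaling} with $A=\sup_{0\le t\le T}\|u(t)\|_\infty$. The rescaled solution is normalised and its supremum is exactly one, so its initial data must satisfy $\|u_0\|_\infty/A>\delta_1$. Thus $A\le\delta_1^{-1}\|u_0\|_\infty$. This bound does not depend on $T$, so the solution is global and \eqref{bound} holds with $C_0=1/\delta_1$.
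\end{proof}

One cannot take $C_0=1$. For the Burgers flux with $\eps=1$ and $u_0(x)=a\,{\rm sgn}\,\Gamma_1(-x)$, formula \eqref{mild} gives $u(1,0)=a\|\Gamma_1\|_{L^1}+O(a^2)$ as $a\to0$. Here $\|\Gamma_1\|_{L^1}>1$, because $\int\Gamma_1=1$ and $\int x^2\Gamma_1=0$.

The theorem also applies to an arbitrary smooth flux with $f''(u_*)>0$ if $\|u_0-u_*\|_\infty$ is below a threshold that is independent of $\eps$. To see this, modify $f$ outside a neighbourhood of $u_*$ so that \eqref{convex} holds; by \eqref{bound} the solution never leaves that neighbourhood.

\section{Convergence and decay}\label{sec:conseq}

\subsection{The rate of convergence as $\eps\to0$}

With Theorem \ref{main} available, Proposition \ref{log} becomes an unconditional error estimate.

\begin{theorem}\label{rate}
Under the assumptions of Theorem \ref{main}, let $M=\|u_0\|_\infty>0$ and $\nu=(\eps/M)^{1/(2s-1)}$. Then
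\begin{equation}\label{hrate}
\|h(t)-\bar h(t)\|_\infty\le CM\nu\log(2+Mt/\nu)\qquad\mbox{for all }t>0.
\end{equation}
Moreover, for each $T>0$ and each bounded interval $I$ there is a constant $C'$, independent of $\eps$, such that for $\nu\le1/2$
\begin{equation}\label{urate}
\int_0^T\!\!\int_I|u-\bar u|^2\le C'\nu|\log\nu|^2.
\end{equation}
If $u_0$ has bounded variation then the right-hand side can be replaced by $C'\nu|\log\nu|$.
\end{theorem}

\begin{proof}
For \eqref{hrate}, reduce to the case $f(0)=f'(0)=0$, rescale as in \eqref{scaling} with $A=C_0M$, and apply Proposition \ref{log}.

The difference $H=h-\bar h$ satisfies, almost everywhere,
$$
\frac{|u-\bar u|^2}{2\Lambda}\le f(u)-f(\bar u)-f'(\bar u)(u-\bar u)=-H_t-f'(\bar u)H_x-\eps Dh.
$$
Times $t\le\nu$ contribute at most $C'\nu$ to \eqref{urate}, by Theorem \ref{main}, so suppose that $\nu<T$. Multiply by a non-negative $\phi\in C_c^\infty(\R)$ with $\phi=1$ on $I$, and integrate by parts over $(\nu,T)\times\R$. Since $|\int\phi Dh|=|\int u\,\p^{2s-1}\phi|\le C'$,
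$$
\int_\nu^T\!\!\int_I|u-\bar u|^2\le C'\sup_{0<t\le T}\|H(t)\|_\infty\Big[1+\int_\nu^T{\rm TV}\big(\phi f'(\bar u(t))\big)\,\d t\Big]+C'\eps,
$$
where TV denotes the total variation. By Oleinik's inequality $x\mapsto\bar u(t,x)-\Lambda x/t$ is non-increasing, so the total variation here is at most $C'(1+1/t)$. If $u_0$ has bounded variation then it is at most $C'$. Both claims now follow from \eqref{hrate}, since $\eps\le M\nu$.
\end{proof}

The powers of $\nu$ are optimal. For the Burgers flux with $u_0(x)=-{\rm sgn}\,x$ the entropy solution is $\bar u(t)=u_0$. Theorem \ref{main} and Lemma \ref{easy} give $\|u_x(t)\|_\infty\le C/\nu$ for $t\ge\nu$. At each such time, therefore, $u-\bar u$ has one sign and modulus at least $1/2$ on one of the intervals $(-c\nu,0)$ and $(0,c\nu)$. So the left-hand side of \eqref{hrate} is at least $c\nu$, and for $I=(-1,1)$ that of \eqref{urate} is at least $c\nu(T-\nu)$.

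\subsection{Decay of periodic solutions}

Oleinik's inequality implies that an entropy solution with period $P$ and mean zero satisfies $\|\bar u(t)\|_\infty\le\Lambda P/t$. This property also passes to \eqref{HV}.

\begin{theorem}\label{decay}
Under the assumptions of Theorem \ref{main}, suppose that $u_0$ has period $P$ and mean $u_*$. Then
$$
\|u(t)-u_*\|_\infty\le\frac{CP}t\qquad\mbox{for all }t>0,
$$
where $C$ depends only on $s$ and $\Lambda$.
\end{theorem}

\begin{proof}
Assume that $u_*=0$, $f(0)=f'(0)=0$, and $u_0\ne0$. The period and the mean are preserved in time. The main step is to find $\kappa=\kappa(s,\Lambda)$ such that if $\|u_0\|_\infty\le M$ then $\|u(t_*)\|_\infty\le M/2$ for some $t_*\le\kappa P/M$. Put $A=C_0M$, which bounds $u$ for all time, and $\eta=1/2C_0$.

If $\eps\le AP^{2s-1}$, rescale as in \eqref{scaling}. The solution $\tilde u$ is normalised and has period $P'=P/\mu\ge1$. Provided that $\kappa\ge\max(T_0,4\Lambda/\delta_0)$, Proposition \ref{small} applies with $T=\kappa P'$ and gives $\|\tilde u(T)\|_\infty\le\eta$. In the original variables this says that $\|u(\kappa P/A)\|_\infty\le M/2$.

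Otherwise, rescale with $A'=\eps/P^{2s-1}>A$ in place of $A$. Now $\tilde u$ has period one and is bounded by $a=A/A'<1$. The energy identity and the Poincar\'e inequality give $\|\tilde u(t)\|_{L^2(0,1)}\le a\e^{-t}$. Since $\tilde u(t)$ has mean zero, Lemma \ref{easy} shows that for $t\ge1$
$$
\|\tilde u(t)\|_\infty^2\le2\|\tilde u(t)\|_{L^2(0,1)}\|\tilde u_x(t)\|_{L^2(0,1)}\le Ca^2\e^{-t}.
$$
This is at most $\eta^2a^2$ at $t=\kappa$ if $\kappa$ is large, and then $\|u(\kappa P/A')\|_\infty\le M/2$.

Let $M_j=2^{-j}\|u_0\|_\infty$. Iterating this step gives times $t_j\le\sum_{i<j}\kappa P/M_i\le\kappa P/M_j$ with $\|u(t_j)\|_\infty\le M_j$. Given $t>0$, take the largest $j$ for which $\kappa P/M_j\le t$, or $j=0$ if there is none. Then $t_j\le t$ and $M_j\le2\kappa P/t$, so Theorem \ref{main}, applied from time $t_j$, yields $\|u(t)\|_\infty\le2C_0\kappa P/t$.
\end{proof}

\section*{Conclusion}

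For the Burgers equation, and for every smooth flux satisfying \eqref{convex}, hyperviscosity of any even order violates the maximum principle by no more than a fixed factor. The boundedness hypothesis in the theory of vanishing hyperviscosity is therefore unnecessary for these fluxes, and up to logarithms the error is no larger than that forced by the width of a shock layer.

The argument does not cover large data for convex fluxes whose second derivative is unbounded or not bounded away from zero, since \eqref{convex} is what makes the constants invariant under rescaling. Nor does it cover fractional dissipation, for which exponential weights are unsuitable, or several space dimensions, where there is no primitive. It would also be interesting to know whether the logarithm in \eqref{hrate} can be removed.

\section*{References}\parindent0pt\parskip7pt

Armstrong, S.N. \& Smart, C.K. (2016) Quantitative stochastic homogenization of convex integral functionals. \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49}, 423--481.

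Avellaneda, M. \& Lin, F.-H. (1987) Compactness methods in the theory of homogenization. \textit{Comm. Pure Appl. Math.} {\bf 40}, 803--847.

Caffarelli, L.A. \& Muler, N.E. (1995) An $L^\infty$ bound for solutions of the Cahn--Hilliard equation. \textit{Arch. Rational Mech. Anal.} {\bf 133}, 129--144.

Dafermos, C.M. (2016) \textit{Hyperbolic conservation laws in continuum physics}. Fourth edition. Springer, Berlin.

De Lellis, C., Otto, F., \& Westdickenberg, M. (2004) Minimal entropy conditions for Burgers equation. \textit{Quart. Appl. Math.} {\bf 62}, 687--700.

Evans, L.C. (2010) \textit{Partial differential equations}. Second edition. American Mathematical Society, Providence, RI.

Giacomelli, L. \& Otto, F. (2005) New bounds for the Kuramoto--Sivashinsky equation. \textit{Comm. Pure Appl. Math.} {\bf 58}, 297--318.

Goldman, M., Josien, M., \& Otto, F. (2015) New bounds for the inhomogenous Burgers and the Kuramoto--Sivashinsky equations. \textit{Comm. Partial Differential Equations} {\bf 40}, 2237--2265.

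Hopf, E. (1950) The partial differential equation $u_t+uu_x=\mu u_{xx}$. \textit{Comm. Pure Appl. Math.} {\bf 3}, 201--230.

Lamy, X. \& Otto, F. (2018) On the regularity of weak solutions to Burgers' equation with finite entropy production. \textit{Calc. Var. Partial Differential Equations} {\bf 57}, 94.

Lions, P.-L. \& Villani, C. (1995) R\'egularit\'e optimale de racines carr\'ees. \textit{C. R. Acad. Sci. Paris S\'er. I Math.} {\bf 321}, 1537--1541.

Nessyahu, H. \& Tadmor, E. (1992) The convergence rate of approximate solutions for nonlinear scalar conservation laws. \textit{SIAM J. Numer. Anal.} {\bf 29}, 1505--1519.

Otto, F. (2009) Optimal bounds on the Kuramoto--Sivashinsky equation. \textit{J. Funct. Anal.} {\bf 257}, 2188--2245.

Panov, E.Yu. (1994) Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. \textit{Math. Notes} {\bf 55}, 517--525.

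Schonbek, M.E. (1982) Convergence of solutions to nonlinear dispersive equations. \textit{Comm. Partial Differential Equations} {\bf 7}, 959--1000.

Tadmor, E. (1993) Super viscosity and spectral approximations of nonlinear conservation laws. pp.~69--82 in Baines, M.J. \& Morton, K.W. (Eds.) \textit{Numerical methods for fluid dynamics IV}. Clarendon Press, Oxford.

Tadmor, E. (2004) Burgers' equation with vanishing hyper-viscosity. \textit{Commun. Math. Sci.} {\bf 2}, 317--324.

Tartar, L. (1979) Compensated compactness and applications to partial differential equations. pp.~136--212 in Knops, R.J. (Ed.) \textit{Nonlinear analysis and mechanics: Heriot-Watt Symposium, Vol.~IV}. Pitman, London.

\end{document}
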